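# Large deviations for the spectrum of Wigner matrices beyond stretched-exponential tails

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bordenave and Caputo proved a large deviation principle (LDP) for the spectral measure of Wigner matrices whose entries have tails $e^{-at^\alpha}$, $0<\alpha<2$. We go beyond this range in two ways. First, we prove a full LDP for tails $e^{-h(t)}$, with $h$ regularly varying and $\log t\ll h(t)\ll t^2$. Second, we treat light tails, where the speed is $n^2$. For a class of symmetric laws containing all bounded ones and the densities $e^{-c|x|^\alpha}$, $\alpha\ge2$, we find the exact rate on a smooth neighbourhood of the semicircle law.

## 1. Introduction

Let $X$ be an $n\times n$ Hermitian matrix with independent entries on and above the diagonal. The entries above the diagonal are copies of $X_{12}$, which has variance 1, and the diagonal entries are copies of $X_{11}$. Put $W=X/\sqrt n$. We write $\mu_A$ for the empirical spectral measure of $A$, $\sigma$ for the semicircle law, $\mu(f)=\int f\,d\mu$, and $m_k(\mu)=\mu(x^k)$.

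### Known results

* Ben Arous and Guionnet [BG] proved the LDP for $\mu_W$ at speed $n^2$ for the Gaussian ensembles.
* Bordenave and Caputo [BC] proved it at speed $n^{1+\alpha/2}$ when $-\log\mathbb P(|X_{ij}|\ge t)\sim at^\alpha$, $0<\alpha<2$, and large entries have independent modulus and argument. Their rate function is explicit only in special cases. Augeri [A1] gave another proof for particular densities, with the rate written as an infimum over finite matrices. Groux [Gr] treated covariance matrices.
* Sparse and infinite-variance matrices, which have other normalisations, are treated in [A2, BGM].
* For non-Gaussian entries with light tails there are concentration bounds $e^{-cn^2}$ [GZ]. The sharp results concern the largest eigenvalue or traces of powers, at lower speeds [GH, CDG, A3].

To my knowledge, no exact rate at speed $n^2$ was known for the spectral measure of a non-Gaussian Wigner matrix; see the accounts in [BGM, Ha]. In physics, related matrix models with $\pm1$ entries were found to agree with spherical models, order by order in the high-temperature expansion [CKPR, AHHM].

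### Notation

Let $\mathcal P\subset\mathcal M$ be the probability and sub-probability measures on $\mathbb R$. Set
$$G_\mu(z)=\int\frac{\mu(dx)}{z-x},\qquad d(\mu,\nu)=\sup_{|z-3i|\le1}|G_\mu(z)-G_\nu(z)|.$$
This metric gives the vague topology on $\mathcal M$, which is compact, and the weak topology on $\mathcal P$. Applying the rank inequality to the entries of $A-B$ of modulus above 1, and the Hoffman–Wielandt inequality to the others, gives
$$d(\mu_A,\mu_B)^2\le \frac Cn\sum_{i,j}\big(|A_{ij}-B_{ij}|^2\wedge1\big).\tag{1}$$

For $\Im z\ge2$, $G_{\sigma\boxplus\nu}(z)$ is the unique fixed point of $w\mapsto G_\nu(z-w)$ in the closed lower half-plane [Bi]. This equation passes to vague limits. It therefore extends $\nu\mapsto\sigma\boxplus\nu$ to a continuous, injective, mass-preserving map of $\mathcal M$.

### Tails heavier than Gaussian

**Assumption H.** The function $h>0$ is continuous, increasing and regularly varying of index $\alpha\in[0,2]$, with $h(t)/\log t\to\infty$ and $h(t)/t^2\to0$. As $t\to\infty$, $X_{12}/t$ and $X_{11}/t$ satisfy LDPs with speed $h(t)$ and rate functions $a$ and $b$. These vanish only at 0 and are positively homogeneous of degree $\alpha$. If $\alpha=2$, then $h(t)/t^2$ is eventually nonincreasing. If $\alpha=0$, then $X$ is real.

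For a Hermitian matrix $A$ of any size $k$, and $\nu\in\mathcal M$, put
$$\mathcal E(A)=\frac1k\Big(\sum_{i<j}a(A_{ij})+\sum_ib(A_{ii})\Big),\qquad \Phi(\nu)=\lim_{\delta\downarrow0}\inf\{\mathcal E(A):d(\mu_A,\nu)<\delta\}.$$

**Theorem 1.** *Under H, $\mu_W$ satisfies the LDP in $\mathcal M$ with speed $nh(\sqrt n)$. The rate is $\Phi(\nu)$ at $\sigma\boxplus\nu$, and $+\infty$ at measures not of this form. If $\alpha>0$, the LDP holds in $\mathcal P$ with a good rate function.*

*If $X$ is real and $a(x)=b(x)=|x|^\alpha$ for real $x\neq0$, then*
$$\Phi(\nu)=\tfrac12\big(m_2(\nu)+m_1(\nu)^2\big)\qquad(\alpha=2,\ \nu\in\mathcal P),$$
$$\Phi(\nu)=\tfrac12\big(1-\nu\{0\}\big)+\tfrac14|\nu-\check\nu|(\mathbb R)\qquad(\alpha=0),$$
*where $\check\nu$ is the reflection of $\nu$. The first expression is $+\infty$ if $m_2(\nu)=\infty$.*

The main theorem of [BC] is the case where $h(t)=t^\alpha$ and each of $a,b$ is a multiple of $|z|^\alpha$ on a closed cone and infinite outside it. New cases include log-normal tails, with speed of order $n\log^2n$, and tails $e^{-t^2/\log t}$, with speed of order $n^2/\log n$.

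### Light tails

**Assumption L.** The matrix $X$ is real. The law $p$ of $X_{12}$ is symmetric, and $\Lambda(u)=\log\mathbb Ee^{uX_{12}}$ is finite with $\Lambda''\le K$ on $\mathbb R$. Also $\mathbb Ee^{\lambda X_{11}^2}<\infty$ for every $\lambda$.

The condition on $p$ holds for every bounded symmetric law. It also holds for even densities $e^{-V}$ with $V$ a bounded perturbation of a uniformly convex function, such as $V=c|x|^\alpha+\text{const}$, $\alpha\ge2$. For bounded laws and for $\alpha>2$, the diagonal may also have law $p$.

Let $L(\theta)=\log\mathbb Ee^{\theta X_{12}^2}$, with Legendre transform $L^*$. For $\mu\in\mathcal P$ with $0<m_2(\mu)<\infty$ and $m_1(\mu)=0$, define
$$\boxed{\,I(\mu)=\frac12L^*(m_2(\mu))+\frac14\log m_2(\mu)-\frac12\iint\log|x-y|\,\mu(dx)\mu(dy)-\frac18\,}$$
and set $I=+\infty$ otherwise.

**Theorem 2.** *Assume L and fix $r\ge3$. There are $\varepsilon,\varepsilon'>0$ for which the following hold.*

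*(a) For every real $f\in C_c^\infty(-r,r)$ with $\|f\|_{C^{10}}\le\varepsilon$,*
$$\lim_n n^{-2}\log\mathbb E\,e^{n\operatorname{Tr}f(W)}=\max_{\mu}\{\mu(f)-I(\mu)\},$$
*and the maximiser $\mu_f$ is unique.*

*(b) At every such $\mu=\mu_f$,*
$$\lim_{\delta\downarrow0}\liminf_n\frac{\log\mathbb P(d(\mu_W,\mu)<\delta)}{n^2}=\lim_{\delta\downarrow0}\limsup_n\frac{\log\mathbb P(d(\mu_W,\mu)<\delta)}{n^2}=-I(\mu).$$
*These measures include every centred push-forward $\mu=T_\#\sigma$ with $T$ smooth and $\|T-\mathrm{id}\|_{C^{11}[-2,2]}\le\varepsilon'$. For $\pm1$ entries we also require $m_2(\mu)=1$.*

*(c) Let $g\in C_c^\infty(\mathbb R)$ be real and not a polynomial of degree at most 2 on $[-2,2]$. There is $t_0>\sigma(g)$ such that, for $\sigma(g)<t<t_0$,*
$$\lim_n n^{-2}\log\mathbb P(\mu_W(g)\ge t)=-\min\{I(\mu):\mu(g)\ge t\}.$$

Thus, near $\sigma$, the law of the entries matters only through the Cramér transform of $X_{12}^2$. For $\pm1$ entries, $I$ is the GOE rate function restricted to $m_1=0$, $m_2=1$.

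Theorem 2 is local, and I do not prove a full LDP at speed $n^2$. The formula for $I$ cannot hold globally. For $\pm1$ entries, the all-ones matrix has probability $e^{-O(n^2)}$ and its spectral measure tends to $\delta_0$, whereas $I(\mu)\to\infty$ as $\mu\to\delta_0$.

To prove Theorem 2 we tilt the law of $X$ by $e^{n\operatorname{Tr}f(W)}$ and remove three rows. We show that the field acting on a single entry is asymptotically Gaussian. This gives a Schwinger–Dyson equation, although $p$ may admit no integration by parts.

## 2. Proof of Theorem 1

Put $v_n=nh(\sqrt n)$ and $k_n=(n^2/v_n)^{1/4}$. Then $k_n\to\infty$, $k_n=o(\sqrt n)$ and $n^2=k_n^4v_n$. By H, $\mathbb P(|X_{ij}|\ge t)\le e^{-ch(t)}$ for large $t$, so all moments are finite. Since $h(t)/\log t\to\infty$,
$$n^2e^{-ch(k_n)}=o(v_n)\quad\text{for every }c>0.\tag2$$
Let $B_{ij}=W_{ij}\mathbf 1\{|X_{ij}|>k_n\}$.

**Step 1: $\mu_W$ and $\sigma\boxplus\mu_B$ are exponentially equivalent.** We use the coupling idea of [BC]. Form $X'$ by replacing each entry of $X$ of modulus above $k_n$ by an independent sample conditioned to have modulus at most $k_n$. Then $X'$ is a Wigner matrix independent of $B$. Put $W'=X'/\sqrt n+B$.

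By (2), the number $N_n$ of replacements on or above the diagonal satisfies $\mathbb Ee^{N_n}\le e^{o(v_n)}$. By (1), $d(\mu_W,\mu_{W'})^2\le Ck_n^2N_n/n^2$. Hence
$$\mathbb P(d(\mu_W,\mu_{W'})>\delta)\le \exp(-c\delta^2k_n^2v_n+o(v_n)).$$

The real and imaginary parts of $x\mapsto(z-x)^{-1}$ are differences of convex Lipschitz functions. For such a convex function $\varphi$, $\mu_{W'}(\varphi)$ is convex and $O(1/n)$-Lipschitz in the entries of $X'$. Talagrand's inequality, as in [GZ], and a finite net of values of $z$ give
$$\mathbb P\big(d(\mu_{W'},\mathbb E[\mu_{W'}|B])>\delta\big)\le C_\delta e^{-c_\delta n^2/k_n^2}=C_\delta e^{-c_\delta k_n^2v_n}.$$

Finally, [BC, Theorem 2.6] states that for any Wigner matrix $Y$ with $\operatorname{Var}Y_{12}=1$ and any deterministic Hermitian $M$,
$$d(\mathbb E\mu_{Y/\sqrt n+M},\sigma\boxplus\mu_M)\le Cn^{-1/2}\big((\mathbb EY_{11}^2)^{1/2}+\mathbb E|Y_{12}|^3\big).$$
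Since $\operatorname{Var}X'_{12}\to1$, this and (1) show that $d(\mathbb E[\mu_{W'}|B],\sigma\boxplus\mu_B)\to0$ uniformly in $B$. This completes Step 1.

By contraction and compactness of $\mathcal M$, it remains to prove the bounds for $\mu_B$ on small balls, with rate $\Phi$.

**Step 2: lower bound.** Fix a $k\times k$ matrix $A$ with $\mathcal E(A)<\infty$. Let $A_n$ consist of $\lfloor n/k\rfloor$ diagonal copies of $A$, padded with zeros. Consider the event that $|W_{ij}-(A_n)_{ij}|<\delta$ at all nonzero positions of $A_n$. It has probability at least $e^{-(\mathcal E(A)+o(1))v_n}$. For small $\delta$ and large $n$, it forces $B_{ij}=W_{ij}$ at those positions.

The other entries are independent of this event, and their contribution to $n^{-1}\sum|B_{ij}|^2$ has mean $o(1)$. By (1), $d(\mu_B,\mu_A)\le C\sqrt k\,\delta$ with conditional probability tending to 1. This proves the lower bound.

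**Step 3: upper bound.** Fix $\delta\in(0,1/2)$. Partition the unit circle into finitely many arcs of length at most $\delta$. For real entries, including the diagonal, use the two points $\pm1$ instead. For each piece $U$, let $u$ minimise $a$ on $\overline U$ and put $\gamma=a(u)\wedge\delta^{-1}$; on the diagonal use $b$. These numbers $\gamma$ are bounded below by some $c>0$ independent of $\delta$.

By H, for large $t$,
$$\mathbb P(|X_{ij}|\ge t,\ X_{ij}/|X_{ij}|\in U)\le e^{-(1-\delta/2)\gamma h(t)}.$$
Let $u_{ij},\gamma_{ij}$ correspond to the piece containing $X_{ij}/|X_{ij}|$, and set
$$h_n(t)=\frac{h(\sqrt n\,t)}{h(\sqrt n)},\qquad Z=\frac1n\sum_{i\le j,\ B_{ij}\ne0}\gamma_{ij}h_n(|B_{ij}|).$$
Integrating the tail bound and using (2),
$$\mathbb Ee^{(1-\delta)v_nZ}\le\big(1+C_\delta e^{-c\delta h(k_n)/2}\big)^{n^2}=e^{o(v_n)}.\tag3$$

Let $\mathcal I=[\delta,1/\delta]$, with the left endpoint replaced by 0 if $\alpha=2$ and the right endpoint by $\infty$ if $\alpha=0$. For large $n$ and $t>k_n/\sqrt n$,
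$$h_n(t)\ge(1-\delta)t^\alpha\ \text{ on }\mathcal I,\qquad t^2\wedge1\le o_\delta(1)\,h_n(t)\ \text{ off }\mathcal I,$$
where $o_\delta(1)\to0$ as $\delta\to0$. The first bound follows from locally uniform convergence of $h_n$ and the monotonicity assumptions. For the second, use Potter's bound $h_n(t)\ge\frac12t^{1+\alpha/2}$ when $t<\delta$ and $\alpha<2$, and $h_n(t)\ge\frac12\delta^{-\alpha}$ when $t>1/\delta$.

Define a Hermitian $A$ by $A_{ij}=|B_{ij}|u_{ij}$ if $i\le j$, $0\neq|B_{ij}|\in\mathcal I$ and $\gamma_{ij}<1/\delta$. Set its other upper entries to zero. Then $\mathcal E(A)\le Z/(1-\delta)$.

We also have $d(\mu_A,\mu_B)^2\le o_\delta(1)Z$. Indeed, consider the contribution to (1) of an entry with $t=|B_{ij}|$. The case $t\notin\mathcal I$ was just bounded. A deleted entry with $t\in\mathcal I$ contributes at most $t^\alpha\le2\delta\gamma_{ij}h_n(t)$. A rotated entry contributes at most $(\delta t)^\alpha$, and there are no rotations when $\alpha=0$.

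Consequently, if $0<s<\Phi(\nu)$, there is $\rho>0$ such that $d(\mu_B,\nu)<\rho$ implies $Z>s$, for all small $\delta$ and large $n$. By (3), this has probability at most $e^{-((1-\delta)s+o(1))v_n}$. The LDP in $\mathcal M$ follows.

If $\alpha>0$, Jensen's inequality gives
$$\mu_A(|x|^\alpha)\le \frac1k\sum_i\big((A^2)_{ii}\big)^{\alpha/2}\le \frac1k\sum_{i,j}|A_{ij}|^\alpha\le C\mathcal E(A).$$
So the compact level sets of $\Phi$ lie in $\mathcal P$, and the LDP restricts to $\mathcal P$.

**Step 4: the formulas.** For $\alpha=2$,
$$\mathcal E(A)=\tfrac12m_2(\mu_A)+\tfrac1{2k}\textstyle\sum_iA_{ii}^2\ge\tfrac12\big(m_2(\mu_A)+m_1(\mu_A)^2\big).$$
Equality holds when the diagonal is constant, which can be arranged by orthogonal conjugation. The right side is lower semicontinuous. Every law with finite variance is a limit of empirical measures with converging first and second moments. The formula follows.

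For $\alpha=0$, call the claimed expression $\Psi$. It is convex, lower semicontinuous and at most 1. The number $k\mathcal E(A)$ counts the edges and loops of the graph of $A$. By convexity, it suffices to check $\mathcal E(A)\ge\Psi(\mu_A)$ for connected graphs. If the graph is a loopless tree, its spectrum is symmetric, and either $A=0$ or $\mathcal E(A)=1-1/k\ge\frac12\ge\Psi(\mu_A)$. Otherwise $\mathcal E(A)\ge1$.

Conversely, approximate the part of $\nu\wedge\check\nu$ away from 0, and the mass missing at infinity, by $2\times2$ blocks with zero diagonal. These cost $\frac12$ per unit mass. Approximate $\nu-\nu\wedge\check\nu$ by $1\times1$ blocks, which cost 1 per unit mass. The total cost is $\Psi(\nu)$. ∎

## 3. Vectors with a weak quadratic interaction

From now on assume L. Let $\delta_0=1/(6K)$. For a real symmetric $N\times N$ matrix $J$ with $\|J\|\le\delta_0$, let
$$\pi_J(dx)\propto e^{x^TJx/2}p^{\otimes N}(dx).$$
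This probability measure is centred, by symmetry. Denote its covariance by $\Gamma_J$. Constants below do not depend on $N$ or $J$.

The next proof uses the Gaussian decoupling idea of Bauerschmidt and Bodineau [BB].

**Lemma 3.** *Let $x\sim\pi_J$ and let $\gamma$ be an independent standard Gaussian vector. Then $\tilde x=x+2\sqrt K\gamma$ has a density $e^{-V}$ with $\nabla^2V\ge1/(8K)$.*

*Proof.* Let $\delta=2\delta_0+1/(4K)$ and $q(dt)\propto e^{-\delta t^2/2}p(dt)$. We first check that the log-Laplace transform of $q$ satisfies $\Lambda_q''\le K$. Given $u$, solve $u=u_0+\delta\Lambda'(u_0)$ and put $m=\Lambda'(u_0)$. Then
$$e^{ut}q(dt)\propto e^{-\delta(t-m)^2/2}e^{u_0t}p(dt).$$
Reweighting by a decreasing function of $(t-m)^2$ lowers the mean of $(t-m)^2$. Thus $\Lambda_q''(u)\le\Lambda''(u_0)\le K$.

Put $A=J+2\delta_0$, so that $0<A\le1/(2K)$. Given $\tilde x=y$, the law of $x$ is proportional to $e^{x^TAx/2+u\cdot x}q^{\otimes N}(dx)$, with $u=y/(4K)$. Up to a constant factor, its partition function is
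$$\int\exp\Big(-\tfrac12(\varphi-u)^TA^{-1}(\varphi-u)+\sum_j\Lambda_q(\varphi_j)\Big)d\varphi .$$
The Brascamp–Lieb inequality gives $\operatorname{Cov}\varphi\le(A^{-1}-K)^{-1}$. Differentiating the logarithm twice in $u$,
$$\operatorname{Cov}(x|\tilde x)=A^{-1}(\operatorname{Cov}\varphi)A^{-1}-A^{-1}\le K(1-KA)^{-1}\le2K.$$
Finally, $\nabla^2V=(4K)^{-1}-(4K)^{-2}\operatorname{Cov}(x|\tilde x)$. ∎

Hence $\tilde x$ satisfies dimension-free Poincaré and Gaussian concentration inequalities, and $\|\Gamma_J\|\le C$. A centred vector with Gaussian concentration for convex Lipschitz functions satisfies the Hanson–Wright inequality [Ad]. Therefore, for $\|B\|\le1$,
$$\mathbb P\big(|x^TBx-\mathbb Ex^TBx|\ge Nt\big)\le Ce^{-cN(t\wedge t^2)}\tag4$$
holds with $\tilde x$ in place of $x$. It also holds for $x$: since $\mathbb E[\tilde x^TB\tilde x|x]=x^TBx+4K\operatorname{Tr}B$, Jensen's inequality transfers the corresponding exponential moment bounds.

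We next need a central limit theorem that survives reweighting of each vector. Unweighted versions for log-concave vectors were studied in [JLV].

**Lemma 4.** *Let $x,y$ be independent with law $\pi_J$. Let $B$ be real, and put $v=N^{-1}\mathbb E(x^TBy)^2$. As $N\to\infty$, uniformly in $J$ and in $B$ of bounded norm,*
$$\sup_{|\phi|,|\psi|\le1}\Big|\mathbb E\,\phi(x)\psi(y)\big(e^{ix^TBy/\sqrt N}-e^{-v/2}\big)\Big|\to0.$$

*Proof.* We first take $\phi=\psi=1$ and work with independent smoothed vectors $\tilde x,\tilde y$. Write $\tilde\Gamma$ for their covariance and $\tilde v$ for the analogue of $v$.

By the Poincaré inequality, each linear form $\nabla F\mapsto\mathbb E\tilde x_jF(\tilde x)$ is bounded in $L^2$. As in [CFP], the Riesz theorem gives a matrix $\tau=\tau(\tilde x)$ with
$$\mathbb E\,\tilde xF(\tilde x)=\mathbb E\,\tau\nabla F(\tilde x),\qquad \mathbb E\|\tau\|_{HS}^2\le CN,\qquad\mathbb E\tau=\tilde\Gamma.$$
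Put $w=B\tilde y/\sqrt N$ and $\chi(t)=\mathbb Ee^{it\tilde x\cdot w}$ for $0\le t\le1$. Then
$$\chi'(t)=-t\,\mathbb E\big[w^T\tau w\,e^{it\tilde x\cdot w}\big].$$

The Poincaré inequality in $\tilde y$ gives $\operatorname{Var}(w^T\tau w|\tilde x)\le C\|\tau\|_{HS}^2/N^2$. At a cost $O(N^{-1/2})$, we may thus replace $w^T\tau w$ by $N^{-1}\operatorname{Tr}(\tau B\tilde\Gamma B^T)$. This function of $\tilde x$ has mean $\tilde v$ and is bounded in $L^2$.

Since $\mathbb Eww^T\le C/N$, the function $\mathbb E[e^{it\tilde x\cdot w}|\tilde x]$ is $O(N^{-1/2})$-Lipschitz, so its variance is $O(1/N)$. It follows that $\chi'=-t\tilde v\chi+O(N^{-1/2})$, and $\chi(1)=e^{-\tilde v/2}+o(1)$.

Now integrate out the two Gaussian noises in $\chi(1)$, one after the other. This produces the factors $e^{-2K|B\tilde y|^2/N}$ and $e^{-2K|B^Tx|^2/N}$. By (4), each exponent in turn can be replaced by its mean. The two means add up to $-(\tilde v-v)/2$, which is bounded. Hence
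$$\mathbb Ee^{ix^TBy/\sqrt N}=e^{-v/2}+o(1).\tag5$$

Finally, put $k(x,y)=e^{ix^TBy/\sqrt N}-e^{-v/2}$, and let $x',y'$ be further independent copies. Two applications of Cauchy–Schwarz, as for quasirandom graphs, bound the fourth power of the supremum by
$$\mathbb E\,k(x,y)\overline{k(x',y)}\,\overline{k(x,y')}k(x',y').$$
Expand the product and apply (5) to the vectors $(x,x')$ and $(y,y')$, which have law $\pi_{J\oplus J}$. The four bilinear forms are uncorrelated, so each of the 16 terms is $\pm e^{-2v}+o(1)$. The signs sum to zero. ∎

## 4. A Schwinger–Dyson equation for the tilted matrix

In this section $X$ has zero diagonal, $f$ is as in Theorem 2(a), and $\mathbb Q_f\propto e^{n\operatorname{Tr}f(W)}\mathbb P$. Test functions are real. Write
$$D_\mu(g)=\iint\frac{g(x)-g(y)}{x-y}\,\mu(dx)\mu(dy).$$
Fix $\theta_0>0$ such that $L$ is smooth near $[-2\theta_0,2\theta_0]$, and such that $L'(\theta)$ and $1/L'(\theta)+2\theta$ lie in $[\frac12,2]$ for $|\theta|\le\theta_0$.

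Call $\mu\in\mathcal P$ *stationary for $f$* if $m_1(\mu)=0$ and there is $|\theta|\le\theta_0$ such that $s:=m_2(\mu)=L'(\theta)$ and
$$D_\mu(g)+2\operatorname{Cov}_\mu(f',g)=(s^{-1}+2\theta)\,\mu(xg)\qquad\text{for all }g\in C_c^\infty.\tag6$$

**Proposition 5.** *If $\varepsilon$ is small, the laws of $\mu_W$ under $\mathbb Q_f$ are tight in $\mathcal P$. Every limit point is carried by stationary measures.*

Split off the first three rows:
$$W=\begin{pmatrix}\xi/\sqrt n&\mathbf x^T/\sqrt n\\ \mathbf x/\sqrt n&M\end{pmatrix},\qquad \mathbf x=(x_1,x_2,x_3),\quad x_i\in\mathbb R^{n-3}.$$
Let $\langle\cdot\rangle$ be expectation under $\mathbb Q_f$ given $M$. Let $\mu_i$ be the spectral measure of $W$ at the $i$th basis vector. Set
$$U_g^{ij}=\sqrt n\,g(W)_{ij},\quad U_g=U_g^{12},\quad s_M=\langle\xi_{12}^2\rangle,\quad\theta_M=\langle\xi_{12}U_{f'}\rangle/s_M .$$
Note that $U_{\mathrm{id}}=\xi_{12}$.

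**Lemma 6.** *Let $\varepsilon$ be small, depending only on $p$ and $r$. Then $|\theta_M|\le\theta_0$. For $g\in C_c^\infty$ and $g_1,g_2\in C_c^\infty\cup\{\mathrm{id}\}$, the following hold as $n\to\infty$, uniformly in $M$.*

1. *All conditional moments of $U_{g_1}$ and $U_{x^2}$ are bounded.*
2. *$\langle d(\mu_1,\mu_2)\rangle\to0$, and the conditional variances of $D_{\mu_1}(g)$ and $\operatorname{Cov}_{\mu_1}(g_1,g_2)$ tend to 0.*
3. *With $\phi_j=U^{1j}_{g_1}U^{1j}_{g_2}$, we have $\langle\phi_2\phi_3\rangle-\langle\phi_2\rangle^2\to0$.*
4. *$s_M-L'(\theta_M)\to0$, and*
$$\langle D_{\mu_1}(g)\rangle+2\langle U_gU_{f'}\rangle-(s_M^{-1}+2\theta_M)\langle\xi_{12}U_g\rangle\to0.$$

*Proof.* **Step 1: a reference measure.** Write $\eta=|\Im z|$. Take a smooth even cutoff $\chi$, supported in $(-1,1)$ and equal to 1 near 0. For $z=u+iy$, put
$$\omega_g(z)=-\frac1\pi\,\bar\partial\Big(\chi(y)\sum_{j=0}^8g^{(j)}(u)\frac{(iy)^j}{j!}\Big).$$
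Integrals against $\omega_g$ are with respect to area. The Helffer–Sjöstrand formula gives
$$g(\lambda)=\int\frac{\omega_g(z)}{z-\lambda},\qquad|\omega_g|\le C\|g\|_{C^9}\,\eta^8.$$
Also $\omega_{g'}=\partial_u\omega_g$. Thus $-\int F'\omega_g=\int F\omega_{g'}$ whenever $F$ is holomorphic off $\mathbb R$ and $|F|+|F'|=O(\eta^{-8})$.

Let $R(z)=(z-M)^{-1}$. For $\|J\|\le\delta_0$, define
$$G(z)=\big(z-n^{-1}\operatorname{Tr}R(z)\Gamma_J\big)^{-1}.$$
The subtracted term is the Cauchy transform of a positive measure of mass at most $C$. Hence $G=G_\nu$ for some $\nu\in\mathcal P$ with $m_2(\nu)\le C$. On the support of $\omega_f$,
$$|G|\le\eta^{-1},\qquad|G'|\le\eta^{-2},\qquad|G^{-1}|\le C\eta^{-1}.$$
The matrix $2\int GR\,\omega_{f'}$ is real symmetric, depends continuously on $J$, and has norm at most $C\varepsilon\le\delta_0$. By Brouwer's theorem, we can fix $J$ such that
$$J=2\int GR\,\omega_{f'}.\tag7$$
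Under the reference law $\mathbb P_0$, let $x_1,x_2,x_3\sim\pi_J$ and $\xi_{12},\xi_{13},\xi_{23}\sim p$ be independent.

**Step 2: the density is bounded in $L^2$.** The upper $3\times3$ corner of $(z-W)^{-1}$ is $S^{-1}$, where
$$S=z-n^{-1/2}\xi-n^{-1}\mathbf x^TR\mathbf x=:G^{-1}-Y.$$
In particular $\|S^{-1}\|\le1/\eta$. The matrix $Y$ is centred under $\mathbb P_0$, and
$$S^{-1}=G+GYS^{-1}.\tag8$$
The logarithmic derivative of $\det(z-W)=\det(z-M)\,G^{-3}\det(1-GY)$ is
$$\operatorname{Tr}(z-W)^{-1}=\operatorname{Tr}R-3G'/G-\operatorname{Tr}(GY)'-\operatorname{Tr}[(GY)'YS^{-1}].$$
Integrate this against $n\omega_f$. The first two terms depend only on $M$. By (7), the third gives $\frac12\sum_ix_i^TJx_i$ plus a constant. Consequently
$$\langle F\rangle=\frac{\mathbb E_0Fe^\Delta}{\mathbb E_0e^\Delta},\qquad\Delta=-n\int\operatorname{Tr}[(GY)'YS^{-1}]\,\omega_f.\tag9$$

Put $\rho(z)=\eta\|Y\|+\eta^2\|Y'\|$. Apply (4) to $(x_1,x_2,x_3)\sim\pi_{J\oplus J\oplus J}$, and use that $p$ is sub-Gaussian. For $0<\eta\le4$ this gives
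$$\mathbb P_0(\rho(z)\ge t)\le Ce^{-cn(t\wedge t^2)}.\tag{10}$$
In particular, $\sqrt n\rho(z)$ has bounded moments of every order.

We have $\|(GY)'\|\le\rho\eta^{-3}$. Since $YS^{-1}=G^{-1}S^{-1}-1$, we also have $\|YS^{-1}\|\le C(\rho\wedge1)\eta^{-2}$ on the support of $\omega_f$. Therefore
$$|\Delta|\le C\varepsilon\int_{[-r,r]\times[-1,1]}n(\rho\wedge\rho^2).$$
For small $\varepsilon$, Jensen's inequality and (10) yield
$$\mathbb E_0e^{2|\Delta|}\le C.\tag{11}$$
So the density in (9) and its reciprocal are bounded in $L^2(\mathbb P_0)$.

By (8), $|U_g|\le C\|g\|_{C^9}\int_{\operatorname{supp}\omega_g}\sqrt n\rho$. Also $U_{x^2}=n^{-1/2}(x_1^Tx_2+\xi_{13}\xi_{23})$. With (4), (10) and (11), this proves item 1 and $\langle U_{f'}^2\rangle\le C\varepsilon^2$. The bound on the reciprocal density and Cauchy–Schwarz give $s_M\ge c(\mathbb E_0|\xi_{12}|)^2$. Hence $|\theta_M|\le C\varepsilon\le\theta_0$.

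Since $G_{\mu_i}=(S^{-1})_{ii}$, (8), (10) and (11) give $\langle d(\mu_i,\nu)\rangle\to0$ for $i\le3$. Moreover $m_1(\mu_1)=0$, and $m_2(\mu_1)=(|x_1|^2+\xi_{12}^2+\xi_{13}^2)/n$ concentrates by (4) and (11). This proves item 2.

**Step 3: the Gaussian limit.** For $i<j$ put $\zeta_{ij}(z)=n^{-1/2}x_i^TR(z)x_j$, so that $\sqrt nY_{ij}=\xi_{ij}+\zeta_{ij}$. Define
$$Q(u)=\int G^2u^2\omega_{f'},\qquad\ell_g(u)=\int G^2u\,\omega_g .$$
Note that $\ell_g(1)=D_\nu(g)$.

By (8), replacing $S^{-1}$ by $G$ in $\Delta$ costs at most $Cn\int\rho^3$, which has mean $O(n^{-1/2})$. Integration by parts turns the resulting expression into $\frac n2\int G^2\operatorname{Tr}(Y^2)\,\omega_{f'}$. Similarly, $S^{-1}=G+G^2Y+G^2Y^2S^{-1}$. Up to errors tending to zero in $\mathbb P_0$-probability, we obtain
$$\Delta\simeq\sum_i\Delta_i+\sum_{i<j}Q(\xi_{ij}+\zeta_{ij}),\qquad U_g^{ij}\simeq\ell_g(\xi_{ij}+\zeta_{ij}).\tag{12}$$
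Here $\Delta_i=\frac12Q(\sqrt nY_{ii})$ is tight and depends only on $x_i$.

Take a rectangle $\Omega=[-r',r']\times[-1,1]$ containing the supports of all the $\omega$'s involved. Let $H$ be the real Hilbert space of $u\in L^2(\Omega,\eta^2)$ with $u(\bar z)=\overline{u(z)}$. The forms $Q$ and $\ell_g$ are real and uniformly bounded on $H$.

The functions $\psi_\lambda(z)=(z-\lambda)^{-1}$ depend continuously on $\lambda$ in $H$ and tend to 0 at infinity. They therefore form a relatively compact set. For $w\in H$, put $b_w(\lambda)=(w,\psi_\lambda)_H$. Then
$$(w,\zeta_{ij})_H=n^{-1/2}x_i^Tb_w(M)x_j,\qquad\mathbb E_0(w,\zeta_{ij})_H^2\le C\mu_M(b_w^2).$$
Summing over tails of an orthonormal basis shows that the $\zeta_{ij}$ are tight in $H$, uniformly in $M$.

To prove items 3 and 4, it suffices to take an arbitrary sequence of minors $M$ of growing size and to prove them along a subsequence. Choose the subsequence so that $\nu$ converges and $(\Delta_i,\xi_{ij},\zeta_{ij})$ converges in law under $\mathbb P_0$. Then $Q$ and $\ell_g$ converge in norm. We keep the same names for their limits.

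Apply Lemma 4 to the joint characteristic function, first to the pair $(x_1,x_2)$ with $x_3$ fixed, and then to the other two pairs. It shows that the limiting $\zeta_{ij}$ are independent with a common centred Gaussian law $\gamma$, and are independent of the $\Delta_i$ and $\xi_{ij}$.

By (11), we may pass to the limit in (9), using (12). The factor $e^{\sum\Delta_i}$ cancels by independence. Thus, under $\langle\cdot\rangle$, the three pairs $(\xi_{ij},\zeta_{ij})$ converge to independent copies of a pair $(t,\zeta)$ with law proportional to
$$e^{Q(t+\zeta)}p(dt)\gamma(d\zeta)=e^{t^2\ell_{f'}(1)+2t\ell_{f'}(\zeta)}\,p(dt)\;e^{Q(\zeta)}\gamma(d\zeta).\tag{13}$$
Joint moments of the $U$'s converge by item 1. This proves item 3.

**Step 4: computing with (13).** The measure (13) is finite, so $e^{Q}\gamma$ is finite by the symmetry $\zeta\mapsto-\zeta$. After normalisation, $e^Q\gamma$ is a centred Gaussian measure. Indeed, the covariance of $\gamma$ is trace class, so in suitable independent standard Gaussian coordinates $Q=\sum q_k\gamma_k^2$ with $\sum|q_k|<\infty$. The tilt only changes the variances of these coordinates.

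Let $c_g$ be the covariance of $\ell_g(\zeta)$ and $\ell_{f'}(\zeta)$ under this Gaussian measure. Put
$$\beta_g=\ell_g(1)+2c_g,\qquad\theta=\beta_{f'}.$$
Under (13), $t$ has law proportional to $e^{\theta t^2}p(dt)$. Given $t$, the variable $\ell_g(t+\zeta)$ has mean $\beta_gt$, and its covariance with $\ell_{f'}(t+\zeta)$ is $c_g$. With $s=\mathbb Et^2$, it follows that
$$s_M\to s,\qquad\langle\xi_{12}U_g\rangle\to s\beta_g,\qquad\langle U_gU_{f'}\rangle\to c_g+s\theta\beta_g.$$
In particular $\theta_M\to\theta$ and $s=L'(\theta)$. Finally, $\langle D_{\mu_1}(g)\rangle\to\ell_g(1)$ and
$$\ell_g(1)+2(c_g+s\theta\beta_g)=(s^{-1}+2\theta)s\beta_g.$$
This proves item 4. ∎

*Proof of Proposition 5.* Expectations are under $\mathbb Q_f$, which is invariant under permutations of the indices. Since $\mu_W=n^{-1}\sum_i\mu_i$, item 2 gives $\mathbb Ed(\mu_1,\mu_W)\to0$. It therefore suffices to study $\mu_1$. By item 1,
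$$\mathbb Em_4(\mu_1)=\sum_j\mathbb E\big((W^2)_{1j}\big)^2\le\mathbb EX_{12}^4+\mathbb EU_{x^2}^2\le C.$$
This gives tightness, and lets the first two moments pass to the limit.

With $\phi_j$ as in item 3,
$$\bar\phi:=\frac1{n-1}\sum_{j\ge2}\phi_j=\frac n{n-1}\operatorname{Cov}_{\mu_1}(g_1,g_2).$$
Exchangeability gives
$$\mathbb E(\phi_2-\bar\phi)(\phi_3-\bar\phi)=-\frac{\mathbb E(\phi_2-\bar\phi)^2}{n-2}\to0.$$
By items 1–3, the left side equals $\mathbb E(\langle\phi_2\rangle-\langle\bar\phi\rangle)^2+o(1)$. Using item 2 again,
$$\langle U_{g_1}U_{g_2}\rangle-\operatorname{Cov}_{\mu_1}(g_1,g_2)\to0\quad\text{in probability}.$$
Insert this into item 4, recalling that $m_1(\mu_1)=0$. Every limit in law $(\mu,\theta)$ of $(\mu_1,\theta_M)$ then satisfies $m_2(\mu)=L'(\theta)$ and (6) almost surely, for each $g$. A countable dense family of $g$'s finishes the proof. ∎

## 5. Proof of Theorem 2

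Write $F(\nu)=\nu(f)-I(\nu)$ and $P_\mu(t)=\int\log|t-x|\,\mu(dx)$.

**Lemma 7.** *If $\varepsilon$ is small, any measure $\mu$ stationary for $f$ is the unique maximiser of $F$. Its support lies in a compact set independent of $f$.*

*Proof.* Put $\kappa=s^{-1}+2\theta$ and $V(x)=\kappa x^2/4-f(x)+\mu(f')x$. For small $\varepsilon$ we have $\frac18\le V''\le2$. Equation (6) reads $D_\mu(g)=2\mu(V'g)$.

By approximation, this holds for $g(x)=(z-x)^{-1}$. With $z=t+i\eta$ it becomes
$$(G_\mu(z)-V'(t))^2=V'(t)^2-2\int\frac{V'(t)-V'(x)}{z-x}\,\mu(dx).$$
The integrand is bounded by 2. So $G_\mu$ is locally bounded up to the real axis, and $\mu$ has no atoms. As $\eta\downarrow0$, the right side tends to a smooth real function $q(t)$, which is positive outside a fixed compact set.

It follows that $\mu$ has the compactly supported Hölder density $\pi^{-1}\sqrt{q_-}$, and that $\Re G_\mu(t+i0)=V'(t)$ on its support. Hence $V-P_\mu$ is $C^1$ and its derivative vanishes on the support. It is strictly convex on each complementary interval. The support is therefore an interval, on which $V-P_\mu$ is constant and minimal.

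Let $\nu$ have mean 0, second moment $s$ and finite logarithmic energy. Recall the standard identity
$$\|\nu-\mu\|_*^2:=\int_0^\infty\frac{|\hat\nu(k)-\hat\mu(k)|^2}k\,dk=-\iint\log|x-y|\,d(\nu-\mu)^{\otimes2}.$$
Expanding the energy around $\mu$ gives
$$F(\nu)-F(\mu)=-(\nu-\mu)(V-P_\mu)-\tfrac12\|\nu-\mu\|_*^2\le-\tfrac12\|\nu-\mu\|_*^2.\tag{14}$$

Every measure with finite $I$ is the dilation $\nu_\lambda$ of such a $\nu$ by some $\lambda>0$. With $f_\lambda(x)=f(\lambda x)$,
$$F(\nu_\lambda)-F(\nu)=\nu(f_\lambda-f)-\tfrac12\big(L^*(\lambda^2s)-L^*(s)\big).$$
Put $w=|\lambda^2-1|\wedge|\lambda^2-1|^2$. We use three estimates.

* The $\dot H^{1/2}$ norm is dilation invariant, so $\|f_\lambda-f\|_{\dot H^{1/2}}\le C\varepsilon(|\log\lambda|\wedge1)$. Hence
$$|(\nu-\mu)(f_\lambda-f)|\le C\varepsilon\sqrt w\,\|\nu-\mu\|_*.$$
* Taking $g(x)=x$ near the support in (6) gives $\mu(xf')=\theta s$. Taylor's formula near $\lambda=1$, and the bound $|f|+|xf'|\le C\varepsilon$ for other $\lambda$, give
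$$\mu(f_\lambda-f)\le\tfrac12\theta s(\lambda^2-1)+C\varepsilon w.$$
* Test the supremum defining $L^*$ at $\theta+u$ with $|u|\le\theta_0$. Since $L'(\theta)=s$ and $L''$ is bounded on $[-2\theta_0,2\theta_0]$,
$$L^*(\lambda^2s)-L^*(s)\ge\theta s(\lambda^2-1)+2cw.$$

Combining these with (14),
$$F(\nu_\lambda)-F(\mu)\le-\tfrac12\|\nu-\mu\|_*^2+C\varepsilon\sqrt w\,\|\nu-\mu\|_*-(c-C\varepsilon)w.$$
For small $\varepsilon$ this is negative unless $\nu=\mu$ and $\lambda=1$. ∎

**Removing the diagonal.** For all $\lambda,\delta>0$, we have $\mathbb P(\sum X_{ii}^2\ge\delta n^2)\le C_\lambda^ne^{-\lambda\delta n^2}$. By (1), deleting the diagonal gives an exponentially equivalent spectral measure at speed $n^2$. We may thus assume zero diagonal in (a) and (b).

**Part (a).** By Proposition 5 and Lemma 7, there is exactly one stationary measure $\mu_f$. It is the unique maximiser, and $\mu_W\to\mu_f$ in $\mathbb Q_f$-probability. Applying this to $tf$ and using bounded convergence,
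$$n^{-2}\log\mathbb Ee^{n\operatorname{Tr}f(W)}=\int_0^1\mathbb E_{\mathbb Q_{tf}}\mu_W(f)\,dt\to\int_0^1\mu_{tf}(f)\,dt.$$
The convex Lipschitz function $\mathcal F(t)=\max_\nu\{t\nu(f)-I(\nu)\}$ has subgradient $\mu_{tf}(f)$ at $t$. So the limit is $\mathcal F(1)-\mathcal F(0)$.

Since $D_\sigma(g)=\sigma(xg)$, the measure $\sigma$ is stationary for $f=0$. As $\iint\log|x-y|\,d\sigma^{\otimes2}=-\frac14$, we get $\mathcal F(0)=-I(\sigma)=0$. This proves (a), and also shows that $I\ge0$.

**Part (b).** Let $A_\delta=\{d(\mu_W,\mu_f)<\delta\}$. Then $\mathbb Q_f(A_\delta)\to1$, and
$$\mathbb P(A_\delta)=\mathbb Ee^{n^2\mu_W(f)}\cdot\mathbb E_{\mathbb Q_f}\big[e^{-n^2\mu_W(f)}\mathbf 1_{A_\delta}\big].$$
Both limits now follow from (a) and the continuity of $\mu\mapsto\mu(f)$.

Next let $\mu=T_\#\sigma$ be as stated, and $s=m_2(\mu)=1+O(\varepsilon')$. Choose $\theta=O(\varepsilon')$ with $L'(\theta)=s$. This is possible because $L''(0)>0$, except for $\pm1$ entries, where we take $\theta=0$. For $|x|\le2$,
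$$P_\mu(T(x))=\frac{x^2}4-\frac12+\int\log\frac{T(x)-T(y)}{x-y}\,\sigma(dy).$$
With $\kappa=s^{-1}+2\theta$, the function $f(t)=\kappa t^2/4-\frac12-P_\mu(t)$ is therefore smooth on $\operatorname{supp}\mu$, with $C^{10}$ norm $O(\varepsilon')$. Extend it to $C_c^\infty(-r,r)$ with norm $O(\varepsilon')\le\varepsilon$. Then
$$D_\mu(g)=2\mu(gP_\mu')=\kappa\mu(xg)-2\mu(f'g).$$
Taking $g=1$ near the support shows that $\mu(f')=0$. So (6) holds, and $\mu=\mu_f$.

**Part (c).** Take $r$ large enough to contain the support of $g$. Put $\lambda_0=\varepsilon/\|g\|_{C^{10}}$ and $t(\lambda)=\mu_{\lambda g}(g)$ for $0\le\lambda\le\lambda_0$. This function is nondecreasing, being a subgradient of a convex function. It is continuous, because stationarity passes to limits of measures with uniformly bounded supports and the stationary measure is unique. By (a), $\lambda\mapsto I(\mu_{\lambda g})$ is continuous too.

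Set $t_0=t(\lambda_0)$. If $t_0=\sigma(g)$, then $I\ge0$ shows that $\sigma$ is the maximiser for $\lambda_0g$. Equation (6) would then make $g'$ affine on $[-2,2]$, which is excluded. Hence $t_0>\sigma(g)$.

For $\sigma(g)<t<t_0$, let $\lambda\in(0,\lambda_0)$ be the largest solution of $t(\lambda)=t$. By (a), $\mu_{\lambda g}$ minimises $I$ on $\{\mu(g)\ge t\}$. Chebyshev's inequality and (a) give the upper bound $-I(\mu_{\lambda g})$. For the lower bound, apply (b) at $\mu_{\lambda'g}$ and let $\lambda'\downarrow\lambda$. ∎

## References

[Ad] R. Adamczak, *A note on the Hanson–Wright inequality for random vectors with dependencies*, Electron. Commun. Probab. 20 (2015).

[AHHM] D. Anninos, S. Hartnoll, L. Huijse, V. Martin, *Large N matrices from a nonlocal spin system*, arXiv:1412.1092.

[A1] F. Augeri, *On heavy-tail phenomena in some large deviations problems*, arXiv:1706.06184.

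[A2] F. Augeri, *Large deviations of the empirical spectral measure of supercritical sparse Wigner matrices*, Adv. Math. (2025).

[A3] F. Augeri, *Nonlinear large deviation bounds with applications to traces of Wigner matrices and cycles counts in Erdős–Rényi graphs*, arXiv:1810.01558.

[BB] R. Bauerschmidt, T. Bodineau, *A very simple proof of the LSI for high temperature spin systems*, J. Funct. Anal. 276 (2019).

[BG] G. Ben Arous, A. Guionnet, *Large deviations for Wigner's law and Voiculescu's non-commutative entropy*, Probab. Theory Related Fields 108 (1997).

[Bi] P. Biane, *On the free convolution with a semi-circular distribution*, Indiana Univ. Math. J. 46 (1997).

[BC] C. Bordenave, P. Caputo, *A large deviation principle for Wigner matrices without Gaussian tails*, Ann. Probab. 42 (2014), 2454–2496.

[BGM] C. Bordenave, A. Guionnet, C. Male, *Large deviations for macroscopic observables of heavy-tailed matrices*, arXiv:2409.14027.

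[CDG] N. Cook, R. Ducatez, A. Guionnet, *Full large deviation principles for the largest eigenvalue of sub-Gaussian Wigner matrices*, arXiv:2302.14823.

[CFP] T. Courtade, M. Fathi, A. Pananjady, *Existence of Stein kernels under a spectral gap, and discrepancy bounds*, arXiv:1703.07707.

[CKPR] L. Cugliandolo, J. Kurchan, G. Parisi, F. Ritort, *Matrix models as solvable glass models*, arXiv:cond-mat/9407086.

[Gr] B. Groux, *Asymptotic freeness for rectangular random matrices and large deviations for sample covariance matrices with sub-Gaussian tails*, arXiv:1505.05733.

[GH] A. Guionnet, J. Husson, *Large deviations for the largest eigenvalue of Rademacher matrices*, Ann. Probab. 48 (2020), 1436–1465.

[GZ] A. Guionnet, O. Zeitouni, *Concentration of the spectral measure for large matrices*, Electron. Commun. Probab. 5 (2000).

[Ha] Y. Han, *Large deviations of the spectral radius of iid subgaussian random matrices*, arXiv:2610.05498.

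[JLV] H. Jiang, Y. T. Lee, S. Vempala, *A generalized central limit conjecture for convex bodies*, in Geometric Aspects of Functional Analysis, Springer (2020).
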